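\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OB}{\mathcal O_B}
\newcommand{\Ab}{\overline A}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}

\title{Special cycles on Shimura curves and the Lang--Trotter problem}
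\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the primes at which a non-CM point of a Shimura curve meets the special cycles. If the point is not isogenous to its other Galois conjugates, and some prime of the quaternion discriminant is inert in the CM field, then almost all of the intersection lies at ordinary primes. It follows unconditionally that the corresponding abelian surface has each such CM field as its Frobenius field infinitely often, and that almost every admissible order in these fields is the endomorphism ring of one of its reductions.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: 11G18, 11G15, 14G35, 14G40.

\section{Introduction}

Kudla, Rapoport and Yang \cite{KRY} assemble the special cycles $\mathcal Z^o(n)$ on the integral model of a Shimura curve into a modular form of weight $3/2$. Sankaran \cite{San} identifies its Shimura lift, for suitable imaginary quadratic fields $k$, with a generating series of unitary cycles, which parametrize maps from elliptic curves with CM by $k$. The arithmetic of these series is extracted by intersecting them with a section of the curve. For a section with CM by another field, the intersections are supersingular and can be computed explicitly. This paper treats sections without CM, where the outcome is the opposite: for a general section, the intersections are almost entirely ordinary.

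The question is closely tied to a conjecture of Lang and Trotter \cite{LT}. They predict that a non-CM elliptic curve over $\Q$ has a given imaginary quadratic field $k$ as its Frobenius field at about $C\sqrt x/\log x$ primes up to $x$. The same heuristic applies to the abelian surfaces parametrized by a Shimura curve. The first difficulty is to show that there are infinitely many such primes. Elkies \cite{Elk} did this for the companion problem of supersingular primes; see \cite{BG} for an analogue on a Shimura curve. Charles \cite{Cha} proved that an elliptic curve acquires CM by $k$ modulo infinitely many primes, and David, Fu and Wang \cite{DFW} obtained $(\log\log x)^{1/2-\varepsilon}$ of them. But these primes might all be supersingular, and the same alternative remains in the work of Wang \cite{Wan}. We know of no published result that separates the two kinds of primes.

Let $B$ be an indefinite quaternion division algebra over $\Q$, with discriminant $D$ and maximal order $\OB$. A \emph{QM surface} is an abelian surface with an action of $\OB$, as in \cite[Definition 2.1]{San}. \emph{All homomorphisms between QM surfaces are required to be $\OB$-linear}, and over a field they are taken over the algebraic closure. Let $A$ be a QM surface over a number field $K$ with $\End(A)=\Z$. At a prime $\mathfrak p$ of good ordinary reduction, the endomorphism ring of the reduction is an order in the Frobenius field $\Q(\pi_{\mathfrak p})$, which is an imaginary quadratic field splitting $B$. Put
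\[ \pi_{A,k}(x)=\#\{\mathfrak p \text{ good and ordinary} : N\mathfrak p\le x,\ \Q(\pi_{\mathfrak p})\simeq k\}. \]
Write $O_d$ for the quadratic order of discriminant $d<0$, and $d_k$ for the discriminant of $k$. We say that $d$ \emph{occurs} if $O_d$ is the endomorphism ring of an ordinary reduction of $A$. We call $d$ \emph{admissible} if no prime factor of $D$ splits in $\Q(\sqrt d)$ or divides the conductor of $O_d$; this is the condition for the Shimura curve to have points with CM by $O_d$. Finally, we call $A$ \emph{generic} if every conjugate $A^\sigma$, $\sigma\in\Gal(\Qb/\Q)$, that is isogenous to $A$ is isomorphic to $A$. For each $B$ there are infinitely many generic surfaces (Proposition \ref{exist}).

\begin{mainthm}[see Theorem \ref{main} and Corollary \ref{generic}]
Let $A$ be a generic QM surface over a number field.
\begin{enumerate}
\item[(i)] Among the admissible $d$ with $|d|\le Y$ and $D\nmid d$, all but $o(Y)$ occur.
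\item[(ii)] Let $k$ be any imaginary quadratic field that splits $B$, with $D\nmid d_k$. Then $d_km^2$ occurs for all but $o(M)$ of the integers $m\le M$ prime to $D$, and
\[ \pi_{A,k}(x)\gg_{A,k}\frac{\log x}{\log\log x}\qquad (x\to\infty). \]
\end{enumerate}
If the field of moduli of $A$ contains $\sqrt\ell$ for a prime $\ell\mid D$ with $\ell\equiv1\pmod 4$, the conditions $D\nmid d$ and $D\nmid d_k$ may be dropped.
\end{mainthm}

The two parts concern, respectively, the coefficients of the weight $3/2$ series and those that enter its Shimura lift. Part (ii) covers all the fields considered in \cite{San}. In the situation of the last sentence it gives the qualitative Lang--Trotter statement in full: $\pi_{A,k}(x)\to\infty$ if and only if $k$ splits $B$. Theorem \ref{main} also treats many surfaces that are not generic, and Remark \ref{limits} describes the cases that remain out of reach.

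Here is a sketch of the proof. Let $P$ be the moduli point of $A$. By the known lower bound for heights of CM points, the total intersection of $P$ with the CM points of discriminant $d$ is $\gg h(d)\log|d|$. As in \cite{Cha}, a fixed finite set of places contributes little once a few $d$ are discarded. The new task is to control all supersingular places together, although their residue characteristics could be exponentially large in $\sqrt{|d|}$.

Suppose that $P$ meets a CM point $Q$ at a place $v\mid p$, and let $\sigma$ be a Frobenius element at $v$ over $\Q$. Then $\sigma P$ meets $\sigma Q$ at $v$ as well. There are two cases.

If $\sigma P$ is not isogenous to $P$, we use an isogeny $\sigma Q\to Q$ of degree $n\ll\sqrt{|d|}$. It shows that $P$ meets the $n$-th Hecke translate of $\sigma P$ at $v$, and the total of these intersections is bounded by a height. This saves a power of $|d|$ on average when $d$ varies freely. When the CM field is fixed it appears to save nothing. However, $n$ is then essentially a norm from that field, and norms have density zero.

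If $\sigma P$ is isogenous to $P$, we transport $\sigma Q$ along the isogeny and obtain a CM point $Q^*$ meeting $P$. When $v$ is supersingular, $\sigma$ conjugates the CM field. It therefore reverses the orientation of $Q$ at the inert primes dividing $D$, the invariant underlying the Frobenius types of \cite[\S4.2]{San}. This forces $Q^*\ne Q$, and two distinct CM points can meet only at small primes. The small supersingular primes are then handled by counting lattice points.

\subsection*{Notation}
We write $G_F=\Gal(\Qb/F)$, and $\chi_\ell\colon G_\Q\to\Z_\ell^\times$ for the cyclotomic character. The class number of $O_d$ is $h(d)$, and $\sigma_1(n)$ is the sum of the divisors of $n$. The quaternion algebra over $\Q_\ell$ generated by anticommuting square roots of $a$ and $b$ is $(a,b)_\ell$. The residue characteristic of a finite place $v$ is always $p$.

\section{Shimura curves and CM points}

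The moduli stack of QM surfaces is a proper Deligne--Mumford stack over $\Z$ \cite[\S3.1]{KRY}. Let $\mathcal X$ be its coarse space, which is projective over $\Z$, and let $X=\mathcal X_\Q$. A point $Q\in X(\Qb)$ corresponds to a QM surface $A_Q$ over $\Qb$. It has good reduction $\Ab_Q$ at each finite place of $\Qb$.

We use the following standard facts; see \cite{Jor} and \cite[Chapter 3]{KRY}. After fixing an element of $\OB$ with square $-D$, each QM surface has a canonical principal polarization. A homomorphism $\phi$ multiplies it by an integer $n(\phi)$, which we call the \emph{degree} of $\phi$. The usual degree is $n(\phi)^2$. The function $n$ is a positive definite quadratic form, it is preserved by reduction, and on endomorphisms it is the reduced norm.

Over $\overline\F_p$ a QM surface is either ordinary or supersingular. In the first case its endomorphism ring is an imaginary quadratic order of discriminant prime to $p$. In the second case it is an order in a definite quaternion algebra over $\Q$, which is ramified at $p$ if $p\nmid D$. In both cases there are at most $24$ automorphisms.

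Let $\CM(d)$ be the set of $Q\in X(\Qb)$ with $\End(A_Q)\simeq O_d$. It is stable under $G_\Q$ and is non-empty exactly when $d$ is admissible. In that case
\begin{equation}\label{card} h(d)\le\#\CM(d)\ll_B h(d), \end{equation}
and its points are defined over the ring class field of $O_d$, which is unramified outside $d$ \cite{Shi}. Endomorphisms of $A_Q$ act on its Lie algebra by scalars. We use this action to identify $\End(A_Q)$ with $O_d\subset\Qb$. All homomorphisms between such surfaces are then $O_d$-linear.

\begin{lemma}\label{hom}
Let $Q,Q'\in\CM(d)$ and $k=\Q(\sqrt d)$.
\begin{enumerate}
\item[(i)] As an abelian surface, $A_Q$ is a product of two elliptic curves with endomorphism ring $O_d$.
\item[(ii)] The lattice $H=\Hom(A_Q,A_{Q'})$ has rank $2$, and the form $n$ on it has discriminant $dc^2$ with $c\mid D$. In particular $n$ takes a value in $[1,D\sqrt{|d|}]$.
\item[(iii)] If $\ell\nmid D$ is inert in $k$, every non-zero value of $n$ on $H$ has even $\ell$-adic valuation.
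\end{enumerate}
\end{lemma}
\begin{proof}
Put $O=O_d\otimes\Z_\ell$. For $\ell\nmid D$, Morita equivalence gives $T_\ell A_Q=T\oplus T$, where $T$ is a lattice of rank $2$ with multiplier ring $O$. Quadratic orders are Gorenstein, so $T\simeq O$. For $\ell\mid D$, the ring $O$ is a discrete valuation ring. Thus $H_1(A_Q,\Z)$ is a projective $O_d$-module, and hence a sum of two invertible ideals. This proves (i).

It follows that $A_Q$ and $A_{Q'}$ are isogenous as abelian surfaces. By Skolem--Noether in $M_2(k)$ the isogeny may be chosen $\OB$-linear, so $H$ has rank $2$. Then
\[ H\otimes\Z_\ell=\Hom_{\OB\otimes O}(T_\ell A_Q,T_\ell A_{Q'}), \]
since the left side is saturated and both sides have rank $2$. For $\ell\nmid D$ this is a free $O$-module generated by an isomorphism. For $\ell\mid D$ both Tate modules are free of rank one over $\OB\otimes\Z_\ell$. A generator over $O$ is then right multiplication by an element not divisible by $\ell$, so its degree has valuation $0$ or $1$. Now (ii) and (iii) follow from $n(\phi a)=n(\phi)N_{k/\Q}(a)$ and the reduction theory of binary forms.
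\end{proof}

The next lemma expresses the change of orientation under conjugation. It is a form of the classical description of fields of definition of CM points, cf.\ \cite{Jor}.

\begin{lemma}\label{orient}
Let $Q\in\CM(d)$, let $\sigma\in G_\Q$ be non-trivial on $\Q(\sqrt d)$, and let $\phi\colon A_{\sigma Q}\to A_Q$ be an isogeny. Then $B\otimes\Q_\ell\simeq(d,-n(\phi)\chi_\ell(\sigma))_\ell$ for every prime $\ell$.
\end{lemma}
\begin{proof}
Let $x=\sqrt d\in\End(A_Q)$. Its conjugate $x^\sigma$ acts on the Lie algebra of $A_{\sigma Q}$ by $-\sqrt d$, so $\phi x^\sigma=-x\phi$. Hence the map $j=\phi\circ\sigma$ on $T_\ell A_Q$ anticommutes with $x$. Both lie in the commutant of $\OB$ on $T_\ell A_Q\otimes\Q$, which is isomorphic to $B\otimes\Q_\ell$. The reduced norm of $j$ is the factor by which it scales the Weil pairing, namely $n(\phi)\chi_\ell(\sigma)$. As $j$ has trace zero, $j^2=-n(\phi)\chi_\ell(\sigma)$.
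\end{proof}

From now on we fix a QM surface $A$ over a number field $K$, with $\End(A)=\Z$ and moduli point $P$. Enlarging $K$, we assume it is Galois over $\Q$. If $A^\sigma$ is isogenous to $A$, we write $A^\sigma\sim A$ and let $\delta(\sigma)$ be the least degree of an isogeny between them. It takes finitely many values.

\begin{definition}\label{obstr}
An imaginary quadratic field $k$ is \emph{obstructed} for $A$ if there is a $\sigma\in G_\Q$, non-trivial on $k$, such that $A^\sigma\sim A$ and
\[ B\otimes\Q_\ell\simeq(d_k,-\delta(\sigma)\chi_\ell(\sigma))_\ell\qquad\text{for all primes }\ell. \]
\end{definition}

We measure intersections by local heights. Fix a projective embedding of $\mathcal X$ over $\Z$, with Weil height $\hgt$. Extend each place $v$ of $K$ to $\Qb$, normalized to restrict to a usual absolute value on $\Q$. For points $Q,Q'$ with coordinate vectors $y,y'$, set
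\[ \lambda_v(Q,Q')=-\log\frac{\|y\wedge y'\|_v}{\|y\|_v\|y'\|_v}\in[0,\infty], \]
using the sup norm at finite places and the Euclidean norm at infinite ones. Then
\begin{equation}\label{tri} \lambda_v(Q,Q')\ge\min\{\lambda_v(Q,Q''),\lambda_v(Q'',Q')\} \end{equation}
at finite places, and the same holds up to $\log2$ at infinite places. For finite $v$ we have $\lambda_v(Q,Q')>0$ if and only if $\Ab_Q\simeq\Ab_{Q'}$. In that case $\lambda_v(Q,Q')\ge\log p$ if both points are defined over fields unramified at $p$.

The functions $\lambda_v(P,\cdot)$ are local heights for the ample divisor $[P]$ on $X_K$. They are non-negative, and the weights $[K_v:\Q_v]$ are bounded. So there are constants $c,C>0$ such that every finite $G_K$-stable multiset $Z\subset X(\Qb)\setminus\{P\}$ satisfies
\begin{equation}\label{height}
\sum_{Q\in Z}(c\hgt(Q)-C)\ \le\ \sum_v\sum_{Q\in Z}\lambda_v(P,Q)\ \le\ C\sum_{Q\in Z}(\hgt(Q)+1).
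\end{equation}
Define the intersection of $P$ with $\CM(d)$ to be
\[ I(d)=\sum_v\sum_{Q\in\CM(d)}\lambda_v(P,Q). \]

\begin{proposition}\label{global}
\begin{enumerate}
\item[(i)] For admissible $d$ with $|d|$ large, $I(d)\gg h(d)\log|d|$.
\item[(ii)] For admissible $d=d_km^2$ with $k$ fixed, $I(d)\ll h(d)\log(2m)$.
\item[(iii)] Suppose $A^\sigma\not\sim A$. Let $Z(\sigma,n)$ be the multiset of quotients of $A^\sigma$ by the kernels of isogenies of degree $n$. Then
\[ \sum_v\sum_{P'\in Z(\sigma,n)}\lambda_v(P,P')\ll\sigma_1(n)\log(2n). \]
\end{enumerate}
\end{proposition}
\begin{proof}
The moduli stack is proper, so the Faltings height $h_F(A_Q)$ is a height on $X$ for the ample Hodge class. Hence each of $h_F(A_Q)$ and $\hgt(Q)$ is bounded by a linear function of the other. An isogeny of usual degree $N$ changes $h_F$ by at most $\frac12\log N$ \cite{Fal}.

By work of Colmez and Nakkajima--Taguchi, an elliptic curve with endomorphism ring $O_d$ has $h_F\ge c_1\log|d|-c_2$, with absolute constants $c_1,c_2>0$; see \cite[\S4]{BHK}. Together with Lemma \ref{hom}(i), \eqref{card} and \eqref{height}, this gives (i). For (ii), such a curve is $m$-isogenous to one of the finitely many curves with endomorphism ring $O_{d_k}$. For (iii), the multiset is $G_K$-stable, does not contain $P$, and has at most $\sigma_1(n)$ elements, each of height $\ll\log(2n)$.
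\end{proof}

\section{Local estimates}

\subsection{Distances and deformations}

Let $v$ be finite. We work over the ring of integers $R$ of a sufficiently large finite extension of $W(\overline\F_p)[1/p]$, over which the surfaces in question extend to abelian schemes.

\begin{lemma}\label{deform}
Let $Q_1\ne Q_2$ be points of $X(\Qb)$ with $t=\lambda_v(Q_1,Q_2)>0$.
\begin{enumerate}
\item[(i)] If $A_{Q_1}\simeq A_{Q_2}$ over $R/\varpi$, then $-\log|\varpi|_v\le t$. Conversely, there is such a $\varpi$ with $-\log|\varpi|_v\ge t/24$.
\item[(ii)] Given an isogeny $A_{Q_1}\to A_{Q_1'}$ of degree $n$ prime to $p$, there is an isogeny $A_{Q_2}\to A_{Q_2'}$ of degree $n$ with $\lambda_v(Q_1',Q_2')\ge t/24$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be the smallest ideal modulo which the two $R$-points of $\mathcal X$ agree. A generator of $J$ has absolute value $e^{-t}$, and the first assertion follows.

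Let $\mathcal U$ be the universal deformation ring of the common reduction, and $G$ the automorphism group of that reduction. The completed local ring of the coarse space is $\mathcal U^G$. The two surfaces give maps $a_1,a_2\colon\mathcal U\to R$, which agree modulo $J$ on $\mathcal U^G$. For $g\in G$, let $J_g$ be generated by the elements $a_1(f)-a_2(gf)$, $f\in\mathcal U$. The surfaces are isomorphic modulo each $J_g$. The residue field is infinite, so a single $f$ gives a generator of every $J_g$. The polynomial $\prod_g(T-gf)$ has coefficients in $\mathcal U^G$, whence
\[ \prod_g\bigl(a_1(f)-a_2(gf)\bigr)\equiv\prod_g\bigl(a_1(f)-a_1(gf)\bigr)=0\pmod J. \]
Thus $\prod_gJ_g\subset J$. As $\#G\le24$, this proves (i).

For (ii), choose $\varpi$ as in (i). The kernel of the isogeny is \'etale, so its image in $A_{Q_2}$ modulo $\varpi$ lifts to an $\OB$-stable subgroup over $R$. The two quotients are isomorphic modulo $\varpi$.
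\end{proof}

\subsection{CM points with a common reduction}

The arguments of this subsection adapt those of Gross--Zagier \cite{GZ} and Kaneko \cite{Kan} for elliptic curves. For the archimedean distance between CM points, compare \cite{Rod}.

We begin with two observations. First, reduction of homomorphisms is injective and its cokernel has no torsion prime to $p$. Consequently, if $Q\in\CM(d)$ has ordinary reduction with endomorphism ring $O_{d_0}$, then
\begin{equation}\label{ordred} d=d_0p^{2s}\quad\text{for some }s\ge0. \end{equation}
Also, a lattice $\Hom(A_Q,A_{Q'})$ of rank $2$ and discriminant prime to $p$ has saturated image, because $n$ is integral on the saturation.

Second, suppose that $p\nmid D$ and $\Ab$ is supersingular. The maximal order of $\End(\Ab)\otimes\Q_p$ has a maximal ideal $\mathfrak P$ with residue field $\F_{p^2}$. All commutators $xy-yx$ of endomorphisms lie in $\mathfrak P$, and elements of $\mathfrak P$ have reduced norm and trace divisible by $p$.

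\begin{lemma}\label{unique}
Let $Q\in\CM(d)$ and $Q'\in\CM(d')$, with $p\nmid2Ddd'$. If an isomorphism $\Ab_Q\simeq\Ab_{Q'}$ identifies $\End(A_Q)\otimes\Q$ with $\End(A_{Q'})\otimes\Q$, then $Q=Q'$.
\end{lemma}
\begin{proof}
Write $\Ab$ for the common reduction and $k$ for the common field. By saturation, $O_d=k\cap\End(\Ab)=O_{d'}$. By Lemma \ref{hom}(ii), the lattice $H=\Hom(A_Q,A_{Q'})$ has saturated image in $\End(\Ab)$, and contains a $\phi$ with $p\nmid n(\phi)$. This $\phi$ normalizes $k$. If it anticommuted with $\sqrt d$, then $2\phi\sqrt d$ would be a commutator of norm prime to $p$, which is impossible. So $\phi\in k$. The image of $H$ is therefore $k\cap\End(\Ab)$, and contains an element of degree $1$.
\end{proof}

\begin{proposition}\label{count}
Let $p\nmid2D$. Suppose that $s\ge2$ distinct CM points, whose discriminants are prime to $p$ and at most $Y$ in absolute value, have the same reduction at $v$. Then this reduction is supersingular, and
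\[ s\ll\frac{Y}{\sqrt p}+\frac{Y^{3/2}}p. \]
If the points all have the same CM field, then $s\ll Y/p$. The implied constants are absolute.
\end{proposition}
\begin{proof}
Identify all the reductions with one surface $\Ab$. A point of discriminant $d$ gives an element $x\in\End(\Ab)$ with $x^2=d$. By Lemma \ref{unique}, no two of these are proportional. Hence $\Ab$ is supersingular.

The elements $x$ have length at most $\sqrt Y$ in the trace zero lattice of $\End(\Ab)$, with quadratic form $\Nrd$. For $x,y,z$ in this lattice, the Gram determinants satisfy
\[ 4\,\mathrm{Gram}(x,y)=\Nrd(xy-yx),\qquad 16\,\mathrm{Gram}(x,y,z)=\Trd((xy-yx)z)^2. \]
The right sides are divisible by $p$ and $p^2$ respectively. So the successive minima satisfy $\nu_1\nu_2\gg\sqrt p$ and $\nu_1\nu_2\nu_3\gg p$. As $\nu_2\le\sqrt Y$, the number of vectors of length at most $\sqrt Y$ is $\ll (Y/\nu_1\nu_2)(1+\sqrt Y/\nu_3)$. This is the first bound.

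Now let all the discriminants be of the form $d_km^2$. Changing signs, we may assume that the elements $x/m$ all reduce to the same square root of $d_k$ modulo $\mathfrak P$. Put $u=x/\sqrt{|d|}$, a unit vector. For two distinct points,
\[ \frac{\Nrd(m'x-mx')}{mm'}=2mm'|d_k|+\Trd(xx')=mm'|d_k|\cdot|u-u'|^2 \]
is a positive integer divisible by $p$. Thus $4\ge|u-u'|^2\ge p/Y$. Comparing areas on the unit sphere gives $s\ll Y/p$.
\end{proof}

\begin{proposition}\label{spacing}
Let $Q\in\CM(d)$ and $Q'\in\CM(d')$ be distinct, with $|d|,|d'|\le Y$. Then $\lambda_v(Q,Q')\ll\log Y$, uniformly in the place $v$.
\end{proposition}
\begin{proof}
Let $v$ be infinite. Any lifts of $Q,Q'$ to the upper half-plane are fixed by elements $x,x'\in\OB$ with squares $d,d'$. Their hyperbolic distance $\rho>0$ satisfies $\Trd(xx')^2=4dd'\cosh^2\rho$. So $4dd'\sinh^2\rho$ is a positive integer, and $\rho\gg1/Y$. The curve $X(\mathbb C)$ is compact and its uniformization has ramification indices at most $3$. Hence $\lambda_v(Q,Q')\le3\log Y+O(1)$.

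Let $v$ be finite. By Lemma \ref{deform}, it suffices to bound $-\log|\varpi|_v$ when the surfaces are isomorphic over $R/\varpi\neq 0$. Regard $x=\sqrt d$ and $x'=\sqrt{d'}$ as endomorphisms of this common reduction. Its endomorphism ring embeds in that of the special fibre.

If $x$ and $x'$ are not proportional, then $a=xx'+x'x$ is an integer with $a^2<4dd'$. The action on the Lie algebra gives $a\equiv2\sqrt d\sqrt{d'}\pmod\varpi$. So $\varpi$ divides $4dd'-a^2$, and $|\varpi|_v\ge(4Y^2)^{-1}$.

If they are proportional, choose $x=m\sqrt{d_k}$ and $x'=m'\sqrt{d_k}$. Then $m'x=\pm mx'$ modulo $\varpi$. For the minus sign, the Lie algebra gives $\varpi\mid2mm'\sqrt{d_k}$, and $|\varpi|_v\ge(2Y)^{-1}$.

For the plus sign, we claim that $p^2\nmid\varpi$. The ideal $p^2R$ has topologically nilpotent divided powers. An isomorphism modulo $p^2$ would therefore identify $H_1^{\rm dR}(A_Q/R)$ with $H_1^{\rm dR}(A_{Q'}/R)$, carrying $m'x$ to $mx'$. On each side the Hodge filtration is the eigenlattice of this operator for the eigenvalue $-mm'\sqrt{d_k}$. So the filtrations would correspond, and by Grothendieck--Messing theory \cite{Mes} the isomorphism would lift to $R$. This contradicts $Q\ne Q'$. Thus $-\log|\varpi|_v<2\log p$. Finally $p\mid2Ddd'$ by Lemma \ref{unique}, so $\log p\ll\log Y$.
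\end{proof}

\subsection{A fixed place}

Instead of equidistribution we use recurrence under a split prime, an idea that goes back to Linnik \cite{Lin}. It works at every place, including those above $D$.

\begin{lemma}\label{recur}
Fix a place $v$, an odd prime $r\nmid D$ and an integer $J\ge1$. There is a $t$ such that, for every admissible $d$ with $(\frac dr)=1$,
\[ \#\{Q\in\CM(d):\lambda_v(P,Q)>t\}\le\#\CM(d)/J. \]
\end{lemma}
\begin{proof}
Let $\Gamma_j\subset X\times X$ be the Hecke correspondence of isogenies that have degree $r^j$ and are not divisible by $r$. It is Zariski closed. For $j\ge1$ it does not contain $(P,P)$, since $\End(A)=\Z$. Choose $t$ such that the set $U=\{Q:\lambda_v(P,Q)>t\}$ has $U\times U$ disjoint from $\Gamma_1,\dots,\Gamma_J$.

Let $\mathfrak r$ be a prime of $O_d$ above $r$. The map $\tau\colon A_Q\mapsto A_Q/A_Q[\mathfrak r]$ permutes $\CM(d)$, and $(Q,\tau^jQ)\in\Gamma_j$. Hence the sets $\tau^j(U\cap\CM(d))$, $0\le j\le J$, are pairwise disjoint.
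\end{proof}

\subsection{Supersingular primes}

Let $\mathcal S$ be the set of rational primes below a supersingular place of $A$. We need Serre's sparsity result in a form that includes places of any residue degree.

\begin{proposition}\label{sparse}
The sum $\sum_{p\in\mathcal S}1/p$ converges.
\end{proposition}
\begin{proof}
Fix $\ell\nmid D$. The Tate module gives a representation $\rho\colon G_K\to\mathrm{PGL}_2(\Z_\ell)$, which has open image \cite{Oht}. Let $\mathcal G$ be the Galois group over $\Q$ of the normal closure of the field cut out by $\rho$. The image $\mathcal H$ of $G_K$ is open and normal in $\mathcal G$, and embeds in a finite power of $\mathrm{PGL}_2(\Z_\ell)$ with open projections. So $\mathcal G$ is an $\ell$-adic Lie group whose Lie algebra is a direct sum of copies of $\mathfrak{sl}_2$. The map $d\rho$ is an isomorphism on one summand $\mathfrak s$ and kills the others.

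At a good supersingular place with residue field $\F_q$, the Frobenius endomorphism $\pi$ is such that $\pi^2/q$ is a root of unity of degree at most $2$. Thus $\pi^{24}$ is a scalar. Put $e=24[K:\Q]$. For almost all $p\in\mathcal S$, the Frobenius class of $p$ then meets the closed analytic subset
\[ C=\{g\in\mathcal G:\rho(g^e)=1\}. \]

We claim that $C$ has empty interior. At an interior point $g$, differentiating $\rho((g\exp ty)^e)=1$ gives $d\rho\bigl(\sum_{i=1}^e\Ad(g)^iy\bigr)=0$ for all $y$. Let $a$ be the length of the orbit of $\mathfrak s$ under $\Ad(g)$. It divides $e$, because $g^e\in\mathcal H$. Every automorphism of $\mathfrak{sl}_2$ fixes a non-zero vector, so we may take $0\ne y\in\mathfrak s$ fixed by $\Ad(g)^a$. The identity becomes $(e/a)\,d\rho(y)=0$, a contradiction.

The set $C$ is stable under conjugation by $\mathcal H$, so it has finitely many conjugates. Their union is a closed, conjugation-stable analytic subset of dimension less than $\dim\mathcal G$. By \cite[Th\'eor\`eme 10]{Ser}, the number of primes $p\le x$ with Frobenius in such a set is $O(x/(\log x)^{1+c})$ for some $c>0$. Partial summation completes the proof.
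\end{proof}

\section{Proof of the main theorem}

\subsection{Conjugation by Frobenius}

Let $S_0$ be a finite set of places of $K$ containing the infinite places, the places of bad reduction, and those above the primes dividing $2D$, the discriminant of $K$, or some $\delta(\sigma)$. For $v\notin S_0$, choose $\sigma_v$ in the decomposition group of $v$ in $G_\Q$, inducing $a\mapsto a^p$ on the residue field. Then
\begin{equation}\label{frob} \lambda_v(\sigma_vP,\sigma_vQ)=\lambda_v(P,Q). \end{equation}

\begin{proposition}\label{key}
Let $v\notin S_0$ and $Q\in\CM(d)$, with $p\nmid d$ and $t=\lambda_v(P,Q)>0$. Put $k=\Q(\sqrt d)$.
\begin{enumerate}
\item[(i)] Suppose that $A^{\sigma_v}\not\sim A$ and $p>D\sqrt{|d|}$. Then there are an integer $n\le D\sqrt{|d|}$ and a point $P'\in Z(\sigma_v,n)$ with $\lambda_v(P,P')\ge t/24$. Moreover, $n$ has even valuation at every prime $\ell\nmid D$ inert in $k$.
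\item[(ii)] Suppose that $A^{\sigma_v}\sim A$, that $v$ is supersingular, and that $k$ is unobstructed. Then $p\ll|d|$ and $t\ll\log|d|$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Lemma \ref{hom} gives an isogeny $A_{\sigma_vQ}\to A_Q$ whose degree $n$ has the stated properties. Since $n<p$, Lemma \ref{deform}(ii) and \eqref{frob} give a point $P'\in Z(\sigma_v,n)$ with $\lambda_v(Q,P')\ge t/24$. Now use \eqref{tri}.

(ii) The field $k$ embeds in a quaternion algebra ramified at $p$, and $p\nmid d$. So $p$ is inert in $k$, and $\sigma_v$ is non-trivial on $k$. Apply Lemma \ref{deform}(ii) and \eqref{frob} to an isogeny $A^{\sigma_v}\to A$ of degree $\delta=\delta(\sigma_v)$. We obtain an isogeny $A_{\sigma_vQ}\to A_{Q^*}$ of degree $\delta$ with $\lambda_v(P,Q^*)\ge t/24$. Hence $\lambda_v(Q,Q^*)\ge t/24$.

If $Q^*=Q$, then Lemma \ref{orient} would show that $k$ is obstructed. So $Q^*\ne Q$. The ring $\End(A_{Q^*})$ contains $\Z+\delta O_d$, so it is an order in $k$ whose discriminant divides $\delta^2d$. Proposition \ref{spacing} now gives $t\ll\log|d|$, and the second bound of Proposition \ref{count} gives $p\ll|d|$.
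\end{proof}

\subsection{The ordinary part of the intersection}

Let $\mathcal V(d)$ be the set of ordinary places $v\notin S_0$ at which $A^{\sigma_v}\sim A$ and the reduction of $A$ has endomorphism ring $O_d$. Let
\[ E(d)=\sum_{v\notin\mathcal V(d)}\ \sum_{Q\in\CM(d)}\lambda_v(P,Q) \]
be the contribution of all other places to $I(d)$. We treat two families $\mathcal F$ of discriminants together, each with a size function $N=N(Y)$:
\begin{enumerate}
\item[(O)] all admissible $d$ with $\Q(\sqrt d)$ unobstructed, and $N=Y$;
\item[(U)] all admissible $d=d_km^2$ for one unobstructed field $k$, and $N=\sqrt Y$.
\end{enumerate}
Put $\mathcal F(Y)=\{d\in\mathcal F:|d|\le Y\}$ and $W=N\sqrt Y$. The classical bounds $\sum_{|d|\le Y}h(d)\ll Y^{3/2}$ and $h(d_km^2)\ll_k\sigma_1(m)$ give, in both cases,
\begin{equation}\label{mass} \sum_{d\in\mathcal F(Y)}\#\CM(d)\ll W. \end{equation}

\begin{theorem}\label{ordinary}
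For either family and any $\varepsilon>0$,
\[ \#\{d\in\mathcal F(Y):E(d)>\varepsilon I(d)\}=o(N). \]
\end{theorem}
\begin{proof}
Fix $0<\eta<1$. Constants implied by $\ll$ and $O$ are independent of $\eta$, and $o(\cdot)$ refers to $Y\to\infty$ with $\eta$ fixed. By Proposition \ref{sparse}, choose $p_0$ with
\begin{equation}\label{tail} \sum_{p\in\mathcal S,\ p>p_0}1/p<\eta. \end{equation}
Let $S$ consist of the infinite places and those with $p\le p_0$. We take $p_0$ so large that $S\supset S_0$, and that $p_0>|d_k|$ in case (U).

Choose also a finite set $\mathcal R$ of odd primes not dividing $D$ such that, for large $Y$, all but $\eta N$ elements of $\mathcal F(Y)$ satisfy $(\frac dr)=1$ for some $r\in\mathcal R$. In case (O) any sufficiently large set works, by the Chinese remainder theorem. In case (U) one large prime split in $k$ works.

\medskip\noindent\emph{Step 1: discarding discriminants.} Remove from $\mathcal F(Y)$:
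\begin{enumerate}
\item[(a)] those $d$ divisible by a prime $p\in\mathcal S$ with $p>p_0$;
\item[(b)] those with $(\frac dr)\ne1$ for all $r\in\mathcal R$;
\item[(c)] those of the form $d_vp^{2s}$, $s\ge1$, where $O_{d_v}$ is the endomorphism ring of the reduction of $A$ at an ordinary place $v\mid p$;
\item[(d)] for each $v$ that lies in $S$ or has $p\le D\sqrt Y$, the discriminant of one point maximizing $\lambda_v(P,\cdot)$ on $\bigcup_{d\in\mathcal F(Y)}\CM(d)$.
\end{enumerate}
Conditions (a) and (b) remove $O(\eta N)$ discriminants. By Chebyshev's bound, (c) and (d) remove $O(\sqrt Y/\log Y)+\#S=o(N)$. Let $\mathcal F'$ be the remaining set, and let $\Sigma=\bigcup_{d\in\mathcal F'}\CM(d)$. By (d), \eqref{tri} and Proposition \ref{spacing},
\begin{equation}\label{depth}
\lambda_v(P,Q)\ll\log Y\qquad\text{for }Q\in\Sigma,\text{ if }v\in S\text{ or }p\le D\sqrt Y.
\end{equation}

For $v\notin S$, put $\Sigma_v=\{Q\in\Sigma:\lambda_v(P,Q)>0\}$. By (a), (c) and \eqref{ordred}, its points have discriminant prime to $p$, and equal to $d_v$ if $v$ is ordinary. So the only places outside $S$ that contribute to $\sum_{d\in\mathcal F'}E(d)$ are those in $\mathcal B=\mathcal B_1\cup\mathcal B_2$, where
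\begin{align*}
\mathcal B_1&=\{v\notin S:\Sigma_v\ne\emptyset,\ A^{\sigma_v}\not\sim A\},\\
\mathcal B_2&=\{v\notin S:\Sigma_v\ne\emptyset,\ A^{\sigma_v}\sim A,\ v\text{ supersingular}\}.
\end{align*}
For $v\in\mathcal B$, let $t_v$ be the maximum of $\lambda_v(P,\cdot)$ on $\Sigma_v$. Comparing each point with a maximizing one, by \eqref{tri} and Proposition \ref{spacing} again, gives
\begin{equation}\label{split}
\sum_{Q\in\Sigma}\lambda_v(P,Q)\le t_v+O\bigl((\#\Sigma_v-1)\log Y\bigr).
\end{equation}

\medskip\noindent\emph{Step 2: the places in $S$.} Apply Lemma \ref{recur} to each $v\in S$ and $r\in\mathcal R$, with $J>\#S/\eta$. Let $t$ be the largest of the resulting constants; it does not depend on $Y$. By (b), \eqref{depth} and \eqref{mass},
\begin{equation}\label{Spart}
\sum_{v\in S}\sum_{Q\in\Sigma}\lambda_v(P,Q)\ll\#S\Bigl(t+\frac{\log Y}J\Bigr)W\le(\eta+o(1))W\log Y.
\end{equation}

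\medskip\noindent\emph{Step 3: the closest points.} In case (O), let $\mathcal N$ be the set of positive integers $n\le D\sqrt Y$. In case (U), keep only those with even valuation at every prime $\ell\nmid D$ inert in $k$. By \eqref{depth}, the places of $\mathcal B_1$ with $p\le D\sqrt Y$ contribute $O(\sqrt Y)$ to $\sum t_v$. To the others we apply Proposition \ref{key}(i). There are only finitely many conjugates $A^\sigma$, so Proposition \ref{global}(iii) yields
\begin{equation}\label{gcd}
\sum_{v\in\mathcal B_1}t_v\ll\sqrt Y+\log Y\sum_{n\in\mathcal N}\sigma_1(n)\ll Y\log Y.
\end{equation}
In case (O) this is $o(W\log Y)$.

In case (U) we have $\#\mathcal N=o(\sqrt Y)$, because the product of $1-\ell^{-1}+\ell^{-2}$ over the inert primes is zero. Since $\sum_{n\le z}\sigma_1(n)^2\ll z^3$, the Cauchy--Schwarz inequality gives $\sum_{n\in\mathcal N}\sigma_1(n)=o(Y)$. So the left side of \eqref{gcd} is again $o(W\log Y)$.

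By Proposition \ref{key}(ii), each $v\in\mathcal B_2$ has $p\ll Y$ and $t_v\ll\log Y$. There are $O(Y/\log Y)$ such places, and they contribute $O(Y)$. In both cases, therefore,
\begin{equation}\label{closest} \sum_{v\in\mathcal B}t_v=o(W\log Y). \end{equation}
We also record that $\#\mathcal B\ll Y$. For $\mathcal B_1$ this follows from \eqref{gcd}, since $t_v\ge\log p$.

\medskip\noindent\emph{Step 4: the remaining points.} By Proposition \ref{count}, only supersingular places can have $\#\Sigma_v>1$. In case (U), that proposition and \eqref{tail} give $\sum_{v\in\mathcal B}(\#\Sigma_v-1)\ll\eta Y=\eta W$. In case (O) they give
\[ \sum_{v\in\mathcal B}(\#\Sigma_v-1)\ll\eta W+Y\sum_{v\in\mathcal B}p^{-1/2}. \]
The last sum is at most $[K:\Q]$ times the sum of $p^{-1/2}$ over the first $O(Y)$ primes, so it is $O(\sqrt{Y/\log Y})$. The second term is thus $o(W)$. Combining this with \eqref{split}, \eqref{Spart} and \eqref{closest}, we obtain
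\begin{equation}\label{total} \sum_{d\in\mathcal F'}E(d)\ll(\eta+o(1))\,N\sqrt Y\log Y. \end{equation}

\medskip\noindent\emph{Step 5: conclusion.} For $\kappa>0$ put
\[ \beta(\kappa)=\limsup_{Y\to\infty}\frac1N\,\#\{d\in\mathcal F(Y):I(d)<\kappa\sqrt Y\log Y\}. \]
We claim that $\beta(\kappa)\to0$ as $\kappa\to0$. For fixed $u>0$, only $O(\sqrt uN)$ elements of $\mathcal F(Y)$ have $|d|<uY$. So by Proposition \ref{global}(i), it suffices that the proportion of $d$ with $h(d)<u\sqrt{|d|}$ tends to zero with $u$.

In case (U) this follows from $h(d_km^2)\gg\varphi(m)$ and $\sum_{m\le M}m/\varphi(m)\ll M$. In case (O), only $O(Y/f)$ discriminants have conductor larger than $f$, which reduces us to fundamental discriminants. For these, the upper density of those with $L(1,(\frac d\cdot))<u$ tends to zero with $u$; see \cite[Theorem 1]{GS}. The class number formula proves the claim.

By \eqref{total} and Step 1,
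\[ \limsup_{Y\to\infty}\frac1N\,\#\{d\in\mathcal F(Y):E(d)>\varepsilon I(d)\}\le\beta(\kappa)+O\Bigl(\eta+\frac{\eta}{\varepsilon\kappa}\Bigr). \]
Let $\eta\to0$, and then $\kappa\to0$.
\end{proof}

\subsection{The main theorem and applications}

\begin{theorem}[Main theorem]\label{main}
Let $A$ be a QM surface over a number field with $\End(A)=\Z$.
\begin{enumerate}
\item[(i)] Among the admissible $d$ with $|d|\le Y$ and $\Q(\sqrt d)$ unobstructed, all but $o(Y)$ occur.
\item[(ii)] Let $k$ be an unobstructed imaginary quadratic field that splits $B$. Then $d_km^2$ occurs for all but $o(M)$ of the integers $m\le M$ prime to $D$, and $\pi_{A,k}(x)\gg\log x/\log\log x$ for large $x$.
\end{enumerate}
\end{theorem}
\begin{proof}
Enlarging the base field does not change the geometric endomorphism rings of the reductions, and finitely many places account for only finitely many $d$. So we may work over the Galois field $K$ fixed above. Apply Theorem \ref{ordinary} with $\varepsilon=1/2$. For all but $o(N)$ of the $d\in\mathcal F(Y)$ we have $E(d)<I(d)$. For such $d$ there are $v\in\mathcal V(d)$ and $Q\in\CM(d)$ with $\lambda_v(P,Q)>0$. In particular $d$ occurs.

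It remains to bound $\pi_{A,k}$. By \eqref{mass}, there are $\gg M$ integers $m\le M$ for which $d=d_km^2$ has such a pair $(v,Q)$ and also satisfies $h(d)\ll M$. Since $p\nmid d$, Proposition \ref{global}(ii) gives
\[ \log p\le\lambda_v(P,Q)\le I(d)\ll M\log M. \]
Distinct $m$ give distinct primes of the original base field, because the endomorphism rings differ. At each of them the Frobenius endomorphism lies in $O_d$ and is not an integer, so it generates $k$. Taking $M=c\log x/\log\log x$, with $c>0$ small, makes all their norms at most $x$.
\end{proof}

\begin{corollary}\label{generic}
Let $A$ be generic, and let $k$ be an imaginary quadratic field that splits $B$. Then $k$ is unobstructed if $D\nmid d_k$, or if $\sqrt\ell\in\Q(P)$ for a prime $\ell\mid D$ with $\ell\equiv1\pmod4$. Moreover, the primes in Theorem \ref{main} may be taken above degree one primes of the field of moduli $\Q(P)$.
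\end{corollary}
\begin{proof}
If $A^\sigma\sim A$, then $\sigma P=P$ and $\delta(\sigma)=1$. In the first case some $\ell\mid D$ is inert in $k$, and the unit $-\chi_\ell(\sigma)$ is a norm from $k\otimes\Q_\ell$. In the second case $\sigma$ fixes $\sqrt\ell$, so $-\chi_\ell(\sigma)$ is a square. In both cases $(d_k,-\chi_\ell(\sigma))_\ell$ is split, whereas $B\otimes\Q_\ell$ is not. Finally, $\sigma_v$ fixes $P$ for every $v\in\mathcal V(d)$.
\end{proof}

An admissible $d$ has conductor prime to $D$, so $D\nmid d$ is equivalent to $D\nmid d_k$. This completes the proof of the theorem in the introduction. We now check that its hypotheses can be met.

\begin{proposition}\label{exist}
For every finite Galois extension $F/\Q$, there are infinitely many generic QM surfaces whose field of moduli contains $F$.
\end{proposition}
\begin{proof}
Embed $X$ over $\Q$ as a non-degenerate curve of degree $e\ge2$ in a projective space. Choose two CM points with different CM fields, and a large prime $p$ that splits completely in $F$ and in their ring class fields. Their reductions $a,b\in\mathcal X(\F_p)$ are ordinary and not isogenous.

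The generic hyperplane section of $X$ has geometric Galois group $S_e$. Apply Hilbert irreducibility, with weak approximation at $p$, to the restriction of scalars from $F$ of the space of hyperplanes. We obtain infinitely many hyperplanes over $F$ with two properties. They pass through $a$ and $b$ modulo every prime above $p$, and their conjugates cut out $e[F:\Q]$ distinct points on which $G_F$ acts as $S_e^{[F:\Q]}$.

These points form one $G_\Q$-orbit, and the field of definition of each contains $F$. At a fixed place above $p$, each conjugate section contains a point reducing to $a$ and a point reducing to $b$. So any two distinct points of the orbit can be conjugated simultaneously to a non-isogenous pair, and are therefore not isogenous. By Lemma \ref{hom}, they are not CM points.
\end{proof}

\begin{remark}\label{limits}
(i) Theorem \ref{main} applies beyond generic surfaces. Suppose that $P$ has rational image on the Atkin--Lehner quotient $X/w_a$, for a proper divisor $a$ of $D$. Then $\delta(\sigma)\in\{1,a\}$ for all $\sigma$. As in Corollary \ref{generic}, every splitting field in which some prime factor of $D/a$ is inert is unobstructed.

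(ii) We prove nothing about obstructed fields. For these the point $Q^*$ in Proposition \ref{key} may equal $Q$, and then nothing in our argument bounds the supersingular primes. For instance, if complex conjugation sends $P$ to $w_DP$, then Definition \ref{obstr} cannot be ruled out by valuations at the inert primes of $D$. For an elliptic curve over $\Q$, complex conjugation obstructs every field, so the original Lang--Trotter problem is not settled here. Our lower bound is also far from the expected order $\sqrt x/\log x$. $\diamond$
\end{remark}

\end{document}
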